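\documentclass[a4paper,onecolumn,prl,nofootinbib]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bra}[1]{\langle #1 |}
\newcommand{\ket}[1]{| #1 \rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Collapse of a conserved charge under repeated local measurements:\\
proof of the sharpening transition in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the collapse of a conserved charge under repeated local measurements undergoes a phase transition in one dimension. The system is the standard charge conserving random circuit on $L$ qubits, seen by an observer who reads the probes but not the gates. For weak probes of fixed strength the collapse takes a time of order $L$, and the conditional variance of the charge in an interval grows as the logarithm of its length. For strong probes the collapse time is $O(\log L)$ and this variance is bounded. This establishes the critical ``charge-fuzzy'' phase predicted by replica field theory.
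\end{abstract}

\maketitle

A conserved quantity can be measured indirectly, by coupling the system to a succession of probes and reading the probes. Bauer and Bernard \cite{BB} analysed this procedure when the coupling preserves a basis of pointer states, as in the photon counting experiment \cite{Guerlin}. If the statistics of the probes distinguish the pointer states, the system collapses on one of them with the Born probability, at an exponential rate given by a relative entropy. In an extended system the probes are local. They couple to the density of the charge, and this density moves between measurements. The outcomes are then no longer independent given the charge, and the time needed for the collapse becomes a many-body question.

The rigorous theory has since been extended to adaptive probes and continuous time \cite{BBB}. Exponential selection of sectors and exponential purification are known well beyond the non-demolition setting \cite{general}. These theorems concern a fixed system, and do not say how the rates depend on its size. That dependence is expected to be singular. Agrawal {\it et al.} \cite{Agrawal} found that a monitored chain of length $L$ has a ``sharp'' phase, in which the charge collapses quickly, and a ``fuzzy'' phase, in which it survives for a time of order $L$. Replica field theory \cite{field,NJ} predicts that the whole fuzzy phase is critical, of Kosterlitz--Thouless type, with logarithmic fluctuations of the charge in an interval. To our knowledge, the existence of this phase in one dimension has so far rested on the replica method and on numerics.

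The model behind these predictions is the following. Qubits sit on a ring of even length $L$. Their basis states $\ket{0},\ket{1}$ carry charges $0$ and $1$. We write $Q_I$ for the charge in a set $I$ of sites and $Q$ for the total charge. Each qubit starts in the state $\sqrt{1-\rho}\,\ket{0}+\sqrt{\rho}\,\ket{1}$, with $0<\rho<1$, so that all values of $Q$ are superposed. In round $t=1,2,\dots$, a gate acts on each pair $\{x,x+1\}$ with $x\equiv t$ mod $2$. The gates are independent, and Haar distributed among the unitaries which conserve the charge. In \cite{Agrawal,field,learn} each qubit is then measured projectively with some probability $\gamma$.

We allow any non-demolition probe in the sense of \cite{BB}. At the end of each round, each qubit meets a fresh probe in a state $\ket{\psi}$, through a unitary $\sum_{\alpha=0,1}U_\alpha\otimes\ket{\alpha}\bra{\alpha}$, and the probe is measured in a finite basis $\ket{i}$. We set
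\[
p(i|\alpha)=|\bra{i}U_\alpha\ket{\psi}|^2,\qquad \gamma=\tfrac12\sum_i|p(i|1)-p(i|0)|,
\]
and call $\gamma$ the strength of the probes. For projective measurements this agrees with the previous meaning of $\gamma$. The observer knows the record $\cR$ of all outcomes up to round $T$, but not the gates. This is the setting of \cite{learn}, and it has the same classical description as the model studied in \cite{field}, see note \cite{model}. Let $q_T(k)$ be the weight of the sector $Q=k$ in the state conditioned on $\cR$. It is a martingale, as in \cite{BB}, and $\E\max_kq_T(k)$ is the probability that the best guess of the charge is right. The charge fluctuations which remain at time $T$ are measured by
\[
v_T=\E\,\Var(Q\,|\,\cR),\qquad v_T(I)=\E\,\Var(Q_I\,|\,\cR).
\]

Our results are as follows. {\it For every $\rho$ there are thresholds $0<\gamma_0<\gamma_1<1$ such that statements $i)$ to $iv)$ hold. In them, $c,C,r_0$ are positive constants which depend only on $\rho$ and $\gamma$, the length $L$ is at least $r_0$, and $I$ is any interval of $r$ sites with $r_0\le r\le\min(T,L/2)$.}\\
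$i)$ If $0<\gamma\le\gamma_0$, the collapse takes a time of order $L$. For $1\le T\le L^2$,
\begin{equation}\label{eq:main}
c\,\frac LT\,\ee^{-CT/L}\;\le\; v_T\;\le\; C\,\frac LT\,\ee^{-cT/L}.
\end{equation}
$ii)$ If $0<\gamma\le\gamma_0$, the charge can be read from the record when $T\gg L$, and no method can read it when $T\ll L$. For all $T\ge1$,
\[
1-2\ee^{-\gamma^2T/2L}\;\le\;\E\max_kq_T(k)\;\le\; C\sqrt{T/L}.
\]
$iii)$ If $0<\gamma\le\gamma_0$, the conditional state remains critical, however large $T$ is:
\[
c\log r\;\le\; v_T(I)\;\le\; C\log r .
\]
$iv)$ If $\gamma\ge\gamma_1$, the collapse takes a time $O(\log L)$ and the fluctuations are bounded:
\[
\E\max_kq_T(k)\ge1-L\ee^{-T},\qquad v_T\le L^3\ee^{-T},\qquad v_T(I)\le C .
\]

The substance lies in the three bounds which limit every observer: the lower bounds in $i)$ and $iii)$, and the upper bound in $ii)$. The other bounds only require an explicit estimator \cite{easy}. Our method is to give the observer more information, until what remains unknown is an integer valued height function in two dimensions, and then to show that this height function is rough. Roughness was first proved for the integer Gaussian field by Fr\"ohlich and Spencer \cite{FS}. The result closest to ours is that of Garban and Sep\'ulveda \cite{GS}, who proved a Kosterlitz--Thouless transition for the reconstruction of a Gaussian field from its values modulo a period. Other approaches rest on correlation inequalities \cite{heights}. Our height function has hard constraints, random frustration, and defects with long range correlations, and is not covered by these works. We remove its integer constraint scale by scale, by exact changes of variables, and then apply the Mermin--Wagner argument in the form due to Pfister \cite{Pfister}. We borrow from \cite{ISV} the ideas of splitting a weight into a smooth part and rare defects, and of using deformations which are constant on the defects. The grouping of defects into islands of increasing size comes from \cite{Gacs}.

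\bigskip

The proofs begin with the classical description of the record \cite{learn}. By Schur's lemma, the average over a gate maps an operator $X$ to $\sum_q\Pi_q\,{\rm tr}(\Pi_qX)/{\rm tr}\,\Pi_q$, where $\Pi_q$ projects on charge $q$ of the pair. This map erases the coherences and exchanges the two qubits with probability $1/2$. The Kraus operators of the probes are diagonal. So consider the symmetric exclusion process in which the $\eta_0(x)$ are independent Bernoulli variables of mean $\rho$, and each gate tosses a fair {\it coin} to decide whether to exchange its two sites. Let the outcome at $(x,t)$ have law $p(\cdot|\eta_t(x))$. Then the conditional state at time $T$ is the law of $\eta_T$ given $\cR$.

Following the content of a site through the exchanges defines a {\it line} $(X_t)$, along which $\eta$ is constant. A line is a Markov chain which preserves the counting measure. The centre of its current gate performs a simple random walk. Lines are negatively correlated \cite{Liggett}: if $F(X)=\prod_tF_t(X_t)$ with all $F_t\ge0$, and $X^x$ is the line at site $x$ at some initial time, then for any set $S$ of sites
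\begin{equation}\label{eq:neg}
\E\prod_{x\in S}F(X^x)\le\prod_{x\in S}\E F(X^x).
\end{equation}
This follows by backward induction on time. Indeed, a gate containing one of the lines averages two weights $u,u'$, and a gate containing two of them contributes $uu'\le(\frac{u+u'}2)^2$.

Two further remarks simplify the three main bounds. First, adding rounds before time $0$ only adds information, and the process is stationary up to a shift of the ring by one site. We may therefore increase $T$ by a bounded amount. We may also translate $I$ by any even number of sites. Second, the record can be produced as follows. {\it Mark} each point $(x,t)$ independently with probability $\gamma$, and put $\bar p(i)=\min_\alpha p(i|\alpha)$. Draw the outcome from $(p(\cdot|\eta_t(x))-\bar p)/\gamma$ at a marked point, and from $\bar p/(1-\gamma)$ at any other point. Once the marks and the values of $\eta$ on them are known, the record carries no further information.

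Our construction uses two large absolute constants $d_0$ and $m$, and the number $\chi$ defined by $24\chi^{1/6}=d_0^{-18}$. It also uses parameters $\zeta,\nu,M,1/\varepsilon,N,1/\gamma_0$, which are chosen large in this order, depending on $\rho$. We take $\varepsilon\le1/100$, $N$ even and $\varepsilon N$ an integer. Until these parameters are fixed, constants $c,C$ are absolute unless a subscript says otherwise.

\bigskip

The first step is to find a height function inside the exclusion process. Put $A=\lfloor3L/4N\rfloor$, and increase $T$ so that $T=(B+\frac12)N^2$ with $B$ odd. Let the process run, without further probes, until time $(B+2)N^2$. Consider the integer points $(a,b)$ of $[0,A]\times[0,B]$, with the sup distance $|\cdot|$. Those with $a+b$ even are {\it nodes}. A node is a {\it source} if $b$ is even and a {\it sink} if $b$ is odd. The other points are {\it faces}, and form a set $\Lambda$. The faces with $a=0$ and $a=A$ form the left and right {\it walls}. Each unit square is called a {\it bond}. One of its diagonals joins a source to a sink, and the other joins two faces, which we call neighbours. Row $b$ consists of the bonds between ordinates $b$ and $b+1$. Its faces form a path from wall to wall. For a function $h$ on $\Lambda$ and a bond $e$ in row $b$, set
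\[
\nabla h_e=(-1)^b\,\big[h(\text{right face of }e)-h(\text{left face of }e)\big].
\]

We place this network in space-time. The node $(a,b)$ sits at position $aN$, at time $bN^2$ if it is a source and at time $(b+2)N^2$ if it is a sink. The sink of a bond thus comes $N^2$ or $3N^2$ rounds after its source. The {\it port} of a node consists of the sites within $\varepsilon N$ of it, at its time. If $0<b<B$ the node also has a {\it room}. This consists of the sites within $N/10$ of it, during the $\varepsilon N^2$ rounds which precede a source or follow a sink. The {\it corridor} of a bond consists of the points within horizontal distance $N/10$ of the straight segment from its source to its sink. In units $(N,N^2)$, these segments are the translates by $2\mathbb Z^2$ of those from $(0,0)$ to $(\pm1,1)$ and $(\pm1,3)$. A corridor therefore stays more than $N/3$ away from the ports and rooms of all nodes other than its own two. In particular, no gate acting in a room acts in a corridor or in another room.

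The {\it pool} of a bond $e$ is the set of pieces of lines which go from its source port to its sink port inside its corridor. If the pool has at least $M$ elements, we choose $M$ of them uniformly at random and call them the {\it wires} of $e$. Let $n_e$ be the number of occupied wires. Wires of different bonds are disjoint, because a wire visits no port other than its two ends.

At a node with a room, prolong its $k\le4M$ wires across the room by following their lines. Suppose that they all stay in the room. Call {\it hidden} the coins of the gates at which two of these prolongations meet. Changing hidden coins does not change the set of points visited. So, given the wires and all other coins, the hidden coins are independent and fair. They generate a random bijection $\pi$ from the $k$ ends in the port to the $k$ far ends. Let $\varpi$ be its conditional law. We declare the node {\it mixing} with probability $\min_{\pi'}\varpi(\pi')/\varpi(\pi)$. Given that the node is mixing, $\pi$ is exactly uniform. If some prolongation leaves the room, the node is not mixing.

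A node is {\it sound} if it has no room, or if it is mixing and its room contains no mark. A bond is {\it sound} if it has wires, its two nodes are sound, and its corridor contains no mark. We now give the observer the marks, the positions of the wires, the list of mixing nodes, and all coins which are not hidden. We also give the value of $\eta$ everywhere, with two exceptions: on the wires of sound bonds, and strictly between the two ends of the prolongations at sound nodes. This includes the value of $\eta$ at every mark.

Let us compute the conditional law of the values carried by the wires of sound bonds. A sound node with a room contributes the probability that a uniform bijection sends the values in its port to the known values at the far ends. This is a constant if the two totals agree, and zero otherwise. The initial state contributes a factor $\rho/(1-\rho)$ for each occupied wire of row $0$. No other factor depends on the unknown values. Hence the $n_e$ of the sound bonds have a law proportional to
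\begin{equation}\label{eq:post}
\Big(\frac\rho{1-\rho}\Big)^{\sum_{e\in{\rm row}\,0}n_e}\ \prod_e\binom M{n_e},
\end{equation}
restricted to a known value of the sum of the $n_e$ around each node with $0<b<B$.

Call $h:\Lambda\to\mathbb Z$ {\it allowed} if it vanishes on the left wall, takes a constant value $h_*$ on the right wall, and has $\nabla h_e=0$ on the unsound bonds. The change $n\to n+\nabla h$ preserves the sums at the nodes, since the rows above and below a node contribute opposite amounts. It changes the sum over row $b$ by $(-1)^bh_*$. The number of rows is odd, so the sum over row $0$ and the sum over all bonds both change by $h_*$. We finally reveal the class of $n$ modulo these changes, and choose a representative $n^\circ$ of that class. Let $\cS$ denote all the information revealed, including $\cR$, and let $\beta$ be the binomial law with parameters $M,\rho$. By (\ref{eq:post}), {\it given $\cS$ we have $n=n^\circ+\nabla h$ on the sound bonds, where $h$ is an allowed function with law}
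\begin{equation}\label{eq:height}
\Prob(h\,|\,\cS)\ \propto\prod_{e\ {\rm sound}}\beta(n^\circ_e+\nabla h_e).
\end{equation}

At time $0$ only the wires of row $0$ are unknown. At time $T$ only those of row $B-1$ are unknown, and the wires of each bond in that row lie within $N/10$ of a point $(a+\frac12)N$. Place $I$ in the middle of the network. Then, with constants determined by $\cS$,
\begin{equation}\label{eq:obs}
Q={\rm const}+h_*,\qquad |Q_I-{\rm const}-h(y_2)+h(y_1)|\le2M .
\end{equation}
Here $y_1,y_2$ are two fixed faces with $|y_1-y_2|=r/N+O(1)$. For large $L$ they are at distance at least $A/7$ from the walls.

\bigskip

The second step is to make most of the weights in (\ref{eq:height}) smooth, and to show that the exceptions are rare. Put $\sigma^2=M\rho(1-\rho)$ and
\[
z(\xi)=\Big(1-\frac{\xi^2}{2\nu\sigma^2}\Big)_+,\qquad w(\xi)=\frac{1-\chi/2}{\sqrt{2\pi\sigma^2}}\;z(\xi)^\nu .
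\]
Choose $\zeta$ with $\zeta^2\rho(1-\rho)\ge1/\chi$. We have $z^\nu\le\ee^{-\xi^2/2\sigma^2}$, and the ratio of the two sides tends to $1$ as $\nu\to\infty$ when $\xi/\sigma$ is bounded. By the de Moivre--Laplace local limit theorem, we can take $\nu\ge80$ and then $M$ so large that, for every integer $n$ and every $\xi$ with $|\xi-(n-\rho M)|\le1$,
\begin{equation}\label{eq:w}
w(\xi)\le\min\big(1,\ee^\nu z(\xi)^\nu\big)\,\beta(n),\qquad\text{and}\qquad w(\xi)\ge(1-\chi)\beta(n)\ \text{ if }|n-\rho M|\le\zeta\sigma .
\end{equation}

Add independent uniform variables $\theta(y)\in[0,1)$ to the heights, and set
\[
\phi=h+\theta,\qquad \xi_e=n_e-\rho M+\nabla\theta_e=n_e^\circ-\rho M+\nabla\phi_e .
\]
Independently for each sound bond, label it {\it good} with probability $w(\xi_e)/\beta(n_e)$. All other bonds are {\it bad}. Let $Y_0$ be the set of faces of the bad bonds.

Put $Z_e=z(\xi_e)^{-2}$ for good bonds and $Z_e=0$ for bad ones. Conditionally on everything except the labels, the $Z_e$ are independent, and $\E Z_e^{40}\le\ee^\nu$ by (\ref{eq:w}). The fortieth central moment of a sum of at most $k$ of them is therefore at most a constant, depending on $\nu$, times $k^{20}$. So there is $C_\nu$, independent of $M$, such that under the same conditioning
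\begin{equation}\label{eq:Z}
\Prob\Big(\sum_{e\in E}Z_e>C_\nu k\Big)\le k^{-20}\qquad\text{for every set $E$ of at most $k$ bonds.}
\end{equation}
We take $M$ so large that $\sigma^2\ge800\,m^2C_\nu$.

Bad bonds have long range correlations, because density fluctuations relax slowly. We only need to control them on scattered sets. Call $S\subset\Lambda$ {\it thin} if its diameter is at most $A^2$ and $\sum_{y'\in S\setminus\{y\}}|y-y'|^{-1/2}\le1/10$ for every $y\in S$. We claim that {\it for a suitable choice of $\varepsilon,N,\gamma_0$, every thin set satisfies}
\begin{equation}\label{eq:thin}
\Prob(S\subset Y_0)\le d_0^{-18|S|}.
\end{equation}

To prove this, let $\omega_e(x)$ be the probability that the line through a site $x$ of the source port of $e$ belongs to the pool, and let $\mu_e=\sum_x\omega_e(x)$. Brownian motion stays in any tube around a straight segment with positive probability, so Donsker's theorem gives $\mu_e\ge c_\varepsilon N$ for large $N$. Put $\kappa=1/(6M)$, and below let $\eta$ be taken at the time of the source of $e$. For large $N$, a bond can only be bad for one of six reasons.\\
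(a) One of its nodes has a room and is not mixing.\\
(b) There is a mark in its corridor or in the room of one of its nodes.\\
(c) $|\sum_x\omega_e(x)(\eta(x)-\rho)|>\kappa\mu_e$.\\
(d) The number of lines in the pool, or the number of occupied ones, differs by more than $\kappa\mu_e$ from its mean given $\eta$.\\
(e) Neither (c) nor (d) holds, but $|n_e-\rho M|>\zeta\sigma$.\\
(f) The bond is sound and $|n_e-\rho M|\le\zeta\sigma$, but it is not labelled good.

Take a thin set of $k$ faces, which are at least $100$ apart, and one bond at each of them. It is enough to show, for each reason, that it applies to all $k$ bonds with probability at most $\chi^k$. Indeed, each face of $S$ has at most $24$ choices of a bond and a reason, and some reason is chosen by a sixth of the faces. This gives the bound $(24\chi^{1/6})^{|S|}$, which is (\ref{eq:thin}).

For (a), condition on the coins of the corridors and on the wires. Different rooms are then independent. Whether a node is mixing involves no coins outside its room, so we may estimate its probability as if all coins were fresh. A given line leaves the room with probability at most $C\varepsilon$, by Doob's inequality. Two lines start within $2\varepsilon N$ of each other, and move as independent walks until they meet at a gate. They fail to meet in $\varepsilon N^2$ rounds with probability at most $C\sqrt\varepsilon$. When they do meet, reversing the coin at their first meeting is a measure preserving involution. It changes only a hidden coin, and replaces $\pi$ by $\pi\circ\tau$, where $\tau$ is the transposition of the two lines. Thus $\E\sum_\pi|\varpi(\pi)-\varpi(\pi\circ\tau)|\le C\sqrt\varepsilon$. Transpositions generate all permutations, so $\E(\max\varpi-\min\varpi)\le C_M\sqrt\varepsilon$. A node therefore fails to be mixing with probability at most $C_M\sqrt\varepsilon$, and we choose $\varepsilon$ to make this less than $\chi/2$.

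For (b), the $k$ events are independent, and each has probability at most $C\gamma N^3$. This is less than $\chi$ when $\gamma\le\gamma_0$, since $\gamma_0$ is chosen last.

For (c), let $0<\lambda\le1$. Let $f(x,t)=\pm\lambda\omega_e(x)$ on the source ports of the $k$ bonds, with any choice of the $k$ signs, and $f=0$ elsewhere. Put $\psi=\ee^f-1$. Applying (\ref{eq:neg}) to the occupied lines and averaging over $\eta_0$ gives
\[
\log\E\exp\sum_{x,t}f(x,t)\eta_t(x)\ \le\ \rho\sum_x\Big(\E\prod_t\big(1+\psi(X^x_t,t)\big)-1\Big).
\]
Expand the product. The terms of first order add up to $\sum_{x,t}\psi(x,t)$, because lines preserve the counting measure. Now consider two of the ports, separated by a time $sN^2$ with $1\le s\le CA^2$, and by a distance $aN$ on the ring. A line from the first visits the second with probability at most $C\min(s^{-1/2},s/a^2)$, by the local bound for the random walk and by Chebyshev's inequality. The network covers only three quarters of the ring, so this is at most $C|y-y'|^{-1/2}$, where $y,y'$ are the corresponding faces. By thinness, a line from one port visits at most $C$ later ones on average. By the Markov property, the terms of order $j$ add up to at most $(C\lambda)^{j-1}\sum|\psi|$ in absolute value. Since $|\psi|\le2|f|$ and $\psi-f\le f^2$, we obtain for small $\lambda$
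\[
\log\E\exp\sum_{x,t}f(x,t)(\eta_t(x)-\rho)\le C\lambda^2\sum_e\mu_e .
\]
Take $\lambda=c\kappa$, apply Markov's inequality, and sum over the signs. The probability of (c) for all $k$ bonds is at most $\prod_e2\ee^{-c\kappa^2\mu_e}$, which is below $\chi^k$ for large $N$.

For (d), membership of the pool is a product of indicator functions along a line. By (\ref{eq:neg}), both counts have variance at most $\mu_e$, given the past up to the time of the source. So (d) has conditional probability at most $2/(\kappa^2\mu_e)$. At least half of the $k$ bonds have the same source time modulo $4N^2$. Among these, bonds with different source times occupy disjoint time intervals, and bonds with the same source time use disjoint sets of coins. Successive conditioning gives the bound $(2/(\kappa^2c_\varepsilon N))^{k/2}$, which is below $\chi^k$ for large $N$.

For (e), condition on $\eta_0$ and on all coins. The choices of wires are independent. In the absence of (c) and (d), the pool has at least $M$ lines, and the fraction of them which are occupied is within $6\kappa=1/M$ of $\rho$. Thus $n_e$ is hypergeometric, with $\E(n_e-\rho M)^2\le M/4+1\le M$. Chebyshev's inequality and the choice of $\zeta$ give the factor $\chi$. For (f), the factor $\chi$ comes from (\ref{eq:w}) and the independence of the labels. This proves (\ref{eq:thin}), and all parameters are now fixed.

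\bigskip

The third step is the heart of the proof. The field $\phi$ is real, but on $Y_0$ it can only be shifted by integers, and $Y_0$ has positive density. We describe an operation which removes this restriction in a small region.

At every stage we have a discrete {\it history} $\cH$, which contains $\cS$ and the labels. It determines a family of subsets of $\Lambda$, the {\it blocks}, and a set $\cL$ of {\it locked} faces. A real function on $\Lambda$ is {\it admissible} if it is constant on each block, integer on $\cL$, zero on the left wall, and equal to a constant integer on the right wall. Admissible functions form a group. A good bond is {\it free} if no block contains both its faces. Put $V=-\log w$, a convex function with values in $(-\infty,\infty]$. We shall maintain the following property: {\it given $\cH$, the field $\phi$ has a density on $\mathbb R^\Lambda$ of the form}
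\begin{equation}\label{eq:gibbs}
W(\phi)\,\ee^{-H(\phi)},\qquad H(\phi)=\sum_{e\ {\rm free}}V(n_e^\circ-\rho M+\nabla\phi_e),\qquad W(\phi+u)=W(\phi)\ \text{ for all admissible }u .
\end{equation}
Initially the blocks are the pairs of faces of bad bonds, and $\cL=Y_0$. Then (\ref{eq:gibbs}) follows from (\ref{eq:height}). Up to normalization, $W$ is the indicator that $\lfloor\phi\rfloor$ is allowed, times the product of $\beta(n_e)-w(\xi_e)$ over the bonds which are sound but bad. The operation will modify $\phi$, but never on the walls or outside the blocks, and it will never modify $\nabla\phi$ on a bond which remains free. The $\xi_e$ and $Z_e$ of free bonds thus keep their original values.

We first record some consequences of (\ref{eq:gibbs}). For an admissible $u$ determined by $\cH$, define
\[
\Delta(u)=H(\phi+u)-H(\phi),\qquad \cC(u)=\frac8{\sigma^2}\sum_{e\ {\rm free}}(\nabla u_e)^2Z_e .
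\]
Where $z>0$ we have $V''\le2/(\sigma^2z^2)$ and $|z'|\le1/\sigma$. A shift of $\xi$ by at most $\sigma z(\xi)/2$ therefore reduces $z$ by at most one half. Hence
\begin{equation}\label{eq:cost}
0\le\Delta(u)+\Delta(-u)\le\cC(u)\qquad\text{if no term of $\cC(u)$ exceeds }1 .
\end{equation}
The invariance of $W$ gives $\E(\ee^{-\Delta(u)}|\cH)\le1$. Let $k\ge1$ be an integer. If $\cC(ku)\le1$, then convexity and (\ref{eq:cost}) give $k\Delta(u)\le\Delta(ku)\le1-\Delta(-ku)\le\ee^{-\Delta(-ku)}$. Therefore
\begin{equation}\label{eq:small}
\E\big(\Delta(u)_+\,{\bf 1}_{\cC(ku)\le1}\,\big|\,\cH\big)\le1/k .
\end{equation}

Let $K$ be a nonempty set of faces which does not meet the walls. Let $g$ be an admissible function which equals $1$ on $\cL\cap K$, and vanishes outside $K$ and on every face with a neighbour outside $K$. Both are determined by $\cH$. Fix $o\in K$ with $g(o)=0$. Let $H_K$ be the part of $H$ which comes from bonds with both faces in $K$. Writing $\{\cdot\}$ for the fractional part, define
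\[
\phi'=\phi+\{\phi(o)\}\,g,\qquad H^*(\phi')=\max\big(H_K(\phi'),\,H_K(\phi'-g)\big).
\]
The map $\phi\mapsto\phi'$ is a shear which fixes $\phi(o)$. It preserves Lebesgue measure and the value of $H-H_K$. Since $\phi$ lies on the segment from $\phi'-g$ to $\phi'$, convexity gives $H_K(\phi)\le H^*(\phi')$. An {\it attempt} on $K$ consists in declaring a success with probability $\exp[H_K(\phi)-H^*(\phi')]$, and a failure otherwise. The result is added to the history. In both cases $K$ becomes a block, so that the new $H$ is $H-H_K$.

After a success, we replace $\phi$ by $\phi'$ and $\cL$ by $\cL\setminus K$. Integer multiples of $g$ were admissible, so the new factor $W$ is proportional to
\[
W\big(\phi'-\{\phi'(o)\}g\big)\,\ee^{-H^*(\phi')}=W\big(\phi'-\phi'(o)\,g\big)\,\ee^{-H^*(\phi')} .
\]
Let $u$ be admissible in the new sense. It is constant on $K$, so it leaves $H^*$ unchanged. It changes the argument of $W$ by $u-u(o)g$, which vanishes on $\cL\cap K$ and is admissible in the old sense. So (\ref{eq:gibbs}) holds, and the field on $K$ can now be shifted by any real number.

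After a failure, we keep $\phi$ and replace $\cL$ by $\cL\cup K$. The failure is called {\it calm} if $\cC(mg)\le1$ and {\it rough} otherwise, and this too is added to the history. The factor $W$ is multiplied by $\ee^{-H_K(\phi)}-\ee^{-H^*(\phi')}$ and by the indicator of the type of failure. Both are unchanged by adding a function which is a constant integer on $K$, so (\ref{eq:gibbs}) holds again. The points $\phi'$ and $\phi'-g$ lie on the segment from $\phi-g$ to $\phi+g$. Given $\phi$, the probability of failure is thus at most $H^*(\phi')-H_K(\phi)\le\Delta(g)_++\Delta(-g)_+$. By (\ref{eq:small}),
\begin{equation}\label{eq:calm}
\Prob(\text{calm failure}\,|\,\cH)\le2/m .
\end{equation}

We also allow attempts on sets $K$ which meet a wall. In that case we keep $\phi$, make $K$ a block, replace $\cL$ by $\cL\setminus K$, and count a success. Admissible functions are then automatically integer on $K$. Their group can only shrink, and (\ref{eq:gibbs}) is preserved.

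\bigskip

The fourth step is to unlock all faces, by making attempts on larger and larger scales. Put
\[
d_{j+1}=d_j^{3/2},\qquad \ell_j=d_j^{5/4},\qquad s_j=d_{j+1}/10,\qquad k_j=\lfloor\tfrac14\log_{10}d_j\rfloor .
\]
We take $d_0$ large enough for the elementary inequalities between these numbers used below. We then take $m$ so large that $(2/m)^{k_j}\le d_j^{-30}$ for all $j$. Let $\cB(y,R)$ denote the closed ball for the sup distance.

Starting from $Y_0$, we define decreasing sets $Y_j$. A point $y\in Y_j$ is {\it isolated} if no $y'\in Y_j$ has $d_j<|y-y'|\le s_j$. Its {\it island} is then $Y_j\cap\cB(y,d_j)$. Two isolated points either have the same island or are more than $s_j$ apart. Choose one isolated point in each island, by a fixed rule, and call it a {\it centre} of level $j$. For each centre $y$ in turn, make attempts on $K=\Lambda\cap\cB(y,R)$ with $R=10d_j,10^2d_j,\dots,10^{k_j}d_j$, and stop at the first success. All these radii are at most $\ell_j$. The set $Y_{j+1}$ is obtained from $Y_j$ by removing the islands at which a success occurred.

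At the start of level $j$, every locked face is within $d_j$ of $Y_j$. This is true for $j=0$. If it is true for $j$, then before each attempt $\cL\cap K\subset\cB(y,R/5)$. For the first attempt this holds because $y$ is isolated, and for the later ones because the previous radius was $R/10$. A success leaves no locked face in $\cB(y,\ell_j)$, and failures only lock faces within $\ell_j\le d_{j+1}$ of $y$. So the statement is true for $j+1$. Note also that the two faces of a bad bond always leave the sets $Y_j$ together, and then lie in the block created by the success.

We must still supply the functions $g$. Let $D_j(y,y')$ be the infimum of the costs of chains of steps from $y$ to $y'$ in the plane. A step costs its length, except that a step between two points of a ball $\cB(y'',\ell_i)$, where $y''$ is a centre of level $i<j$, may be made at no cost. We claim that
\begin{equation}\label{eq:metric}
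D_j(y,y')\le|y-y'|\le2D_j(y,y')+d_j/4 .
\end{equation}
We prove the second inequality by induction, with $2$ replaced by $a_j=1+12\sum_{i<j}\ell_i/s_i\le2$. Consider a chain of cost $D$ for $D_{j+1}$. We may assume that it uses each ball of level $j$ at most once. If it uses $k$ of them, the rest of the chain consists of $k+1$ chains for $D_j$. Those which join two of the balls span at least $s_j-2\ell_j$, and so cost at least $s_j/4$. Hence $k\le1+4D/s_j$, and
\[
|y-y'|\le a_jD+(k+1)d_j/4+2k\ell_j\le a_{j+1}D+4\ell_j\le a_{j+1}D+d_{j+1}/4 .
\]

For the attempt of radius $R$ at a centre $y$ of level $j$, we take
\[
g=\min\big(1,\,(2-5D_j(y,\cdot)/R)_+\big).
\]
By (\ref{eq:metric}), $g=1$ on $\cB(y,R/5)$, $g=0$ outside $\cB(y,9R/10)$, and $|\nabla g|\le5/R$. This function is constant on the blocks created at levels below $j$, by the definition of $D_j$. Any block not contained in one of those lies either inside $\cB(y,R/5)$ or outside $K$. So $g$ has all the required properties when $K$ avoids the walls. By the choice of $M$, a rough failure implies
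\begin{equation}\label{eq:rough}
\sum_{e\subset\cB(y,R)}Z_e>\frac{\sigma^2R^2}{200\,m^2}\ge4C_\nu R^2 .
\end{equation}
For given $y$ and $R$, this event has probability at most $R^{-40}$, by (\ref{eq:Z}).

We can now show that few faces survive: {\it for every face $y$ and every $j$ with $d_j\le A^2$,}
\begin{equation}\label{eq:survive}
\Prob(y\in Y_j)\le d_j^{-6}.
\end{equation}
Suppose that $y\in Y_{i+1}$. If $y$ was not isolated at level $i$, choose $y'\in Y_i$ with $d_i<|y-y'|\le s_i$, and give the pair $(y,i+1)$ the two children $(y,i)$ and $(y',i)$. Otherwise, all $k_i$ attempts failed at a centre within $d_i$ of $y$. We then call $(y,i+1)$ a calm leaf if all these failures were calm, and a rough leaf if not. Pairs $(y,0)$ are called initial leaves. Starting from $(y,j)$ with $y\in Y_j$, this produces a binary tree.

Fix one possible tree, with the types of its leaves. The descendants of a pair of level $i$ lie within $s_0+\dots+s_{i-1}\le d_i/5$ of it. So two leaves which descend from the two different children, of level $i$, of some pair are at least $3d_i/5$ apart. This has three consequences. First, the initial leaves form a thin set, since $\sum_i2^i(3d_i/5)^{-1/2}\le1/10$. By (\ref{eq:thin}), the probability that they all lie in $Y_0$ is at most a product of factors $d_0^{-18}$, one for each of them. Second, different calm leaves concern different attempts. Applying (\ref{eq:calm}) to these attempts in the order in which they are made, the probability that all calm leaves occur is at most a product of factors $d_i^{-30}$, one for each calm leaf of level $i+1$. Third, a rough leaf of level $i+1$ requires (\ref{eq:rough}) for one of at most $(2d_i+1)^2$ centres and one of the radii. This has probability at most $d_i^{-30}$, and involves only bonds within $2\ell_i$ of the leaf. These regions are disjoint for different leaves, and the $Z_e$ are conditionally independent, so these factors multiply too.

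The probability that three events all occur is at most the geometric mean of their probabilities. The tree therefore occurs with probability at most the product of $d_0^{-6}$ for each initial leaf and $d_i^{-10}$ for each leaf of level $i+1$. Let $\Sigma_j$ be the largest value, over $y$, of the sum of these products over all trees with root $(y,j)$. Then
\[
\Sigma_0=d_0^{-6},\qquad \Sigma_{j+1}\le(2s_j+1)^2\,\Sigma_j^2+2d_j^{-10}.
\]
If $\Sigma_j\le d_j^{-6}$, the right hand side is at most $d_j^{-9}=d_{j+1}^{-6}$. This proves (\ref{eq:survive}).

\bigskip

We are ready to prove $i)$ and $ii)$. From now on, constants may depend on $\rho$ and $\gamma$, and $L$ is large. Suppose that $u$ is admissible and that a function $O$ satisfies $O(\phi+u)=O(\phi)+k$. Let $\Omega$ be the integral of the minimum of the density (\ref{eq:gibbs}) and its translate by $u$. Since $x^2+(x+k)^2\ge k^2/2$, we have $\Var(O|\cH)\ge k^2\Omega/4$. Moreover $\Omega=\E(\min(1,\ee^{-\Delta(\pm u)})|\cH)$ for either sign. The sum $\Delta(u)+\Delta(-u)$ is nonnegative, and one of its two terms is at most half of it. Averaging over the two signs gives
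\begin{equation}\label{eq:var}
\Var(O\,|\,\cH)\ge\frac{k^2}8\,\E\big(\ee^{-[\Delta(u)+\Delta(-u)]/2}\,\big|\,\cH\big).
\end{equation}

Let $T\le L^2$, so that $B\le CA^2$. Let $J$ be the largest index with $d_J\le A/2$, and carry out the levels $j<J$. Since $d_J\ge(A/2)^{2/3}$, it follows from (\ref{eq:survive}) that $Y_J$ is empty except with probability $CA^3A^{-4}\le C/L$. When it is empty, no face is locked. By (\ref{eq:metric}), the function
\[
f=\min\big(1,\,4D_J(\cdot,\text{left wall})/A\big)
\]
then equals $1$ on the right wall, is admissible, and has $|\nabla f|\le4/A$. The field has not been modified on the walls. So by (\ref{eq:obs}), $Q$ is a function of $\phi$ given $\cH$, and adding $kf$ to $\phi$ adds $k$ to $Q$ for every integer $k$. By (\ref{eq:Z}) and the bound on $\E Z_e^{40}$, except with a further probability $C/L$ we have
\begin{equation}\label{eq:final}
\cC(kf)\le Ck^2T/L\quad\text{for all }k,\qquad \max_eZ_e\le\sqrt A .
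\end{equation}
Take $k=\lceil\sqrt{L/T}\,\rceil$. Each term of $\cC(kf)$ is then at most $CL^{-1/2}\le1$, and $\cC(kf)\le C(1+T/L)$. Since $\cH$ contains $\cR$, equations (\ref{eq:cost}) and (\ref{eq:var}) give
\[
v_T\ge\E\,\Var(Q\,|\,\cH)\ge c\,(L/T)\,\ee^{-CT/L},
\]
which is the lower bound in (\ref{eq:main}).

For $ii)$, observe that when $Y_J$ is empty,
\[
\max_q\Prob(Q=q|\cH)\le\sum_q\big[\Prob(Q=q|\cH)-\Prob(Q=q+1|\cH)\big]_+\le\E\big((1-\ee^{-\Delta(f)})_+\,\big|\,\cH\big).
\]
Take $k=\lfloor c\sqrt{L/T}\rfloor$, with $c$ so small that (\ref{eq:final}) implies $\cC(kf)\le1$. If $k\ge1$, then (\ref{eq:small}) gives $\E\max q_T\le1/k+C/L\le C\sqrt{T/L}$. If $k=0$, or if $T>L^2$, this bound is trivial.

The opposite bounds hold for every $\gamma>0$. Choose a set $\Gamma$ of outcomes with $p(\Gamma|1)-p(\Gamma|0)=\gamma$. Let $\tilde\eta_t(x)$ be the indicator that the outcome at $(x,t)$ lies in $\Gamma$, and put $\hat\eta=(\tilde\eta-p(\Gamma|0))/\gamma$. Given $\eta$, the $\hat\eta_t(x)$ are independent, have mean $\eta_t(x)$, and range over an interval of length $1/\gamma$. By Hoeffding's inequality, $\hat Q=T^{-1}\sum_{x,t}\hat\eta_t(x)$ satisfies
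\[
\Prob(|\hat Q-Q|\ge s)\le2\ee^{-2\gamma^2s^2T/L}.
\]
The integer nearest to $\hat Q$ equals $Q$ unless $|\hat Q-Q|\ge1/2$, and its error is always at most $2|\hat Q-Q|$. This gives the lower bound in $ii)$ and, after integration over $s$, the upper bound in (\ref{eq:main}).

\bigskip

Statement $iii)$ uses the same construction with a logarithmic deformation. No upper limit on $T$ is needed. Let $J$ now be the smallest index with $d_J\ge A$, so that $d_J\le A^{3/2}$, and carry out the levels $j<J$. Let $\cG$ be the event that, for every $j\le J$, no point of $Y_j$ is within $d_{j+1}$ of $y_1$ or $y_2$. By (\ref{eq:survive}), it fails with probability at most $18\sum_jd_j^{-3}\le1/4$. On $\cG$ no block contains $y_1$ or $y_2$, so $\phi$ has its original values there. Also, no locked face is within $A$ of $y_2$.

On $\cG$ we have $|y-y_2|\le4D_J(y,y_2)$ for all $y$. Indeed, consider a chain from $y_2$ to $y$ of cost $D$ which uses at least one ball, and let $i$ be the highest level used. The chain reaches distance $d_{i+1}-\ell_i$ from $y_2$, so (\ref{eq:metric}) for $D_{i+1}$ gives $d_{i+1}/4\le2D$. A second application of (\ref{eq:metric}) gives $|y-y_2|\le4D$.

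Put $r_*=|y_1-y_2|/10$ and, for real $k>0$,
\[
u=k\Big(1-\frac{\log(1+D_J(\cdot,y_2))}{\log(1+r_*/4)}\Big)_+ .
\]
On $\cG$ this function vanishes outside $\cB(y_2,r_*)$, and hence at $y_1$, on the walls and on $\cL$. It is admissible, and it adds $k$ to $O=\phi(y_2)-\phi(y_1)$. If $\delta_e$ is the distance from $y_2$ to the nearer face of $e$, then
\[
\cC(u)\le\frac{Ck^2}{(\log r)^2}\sum_{e:\ \delta_e\le r_*}\frac{Z_e}{(1+\delta_e)^2}.
\]
The right hand side has mean at most $Ck^2/\log r$. Take $k^2=c\log r$ with $c$ small. Then, with probability at least $1/2$, both $\cG$ and $\cC(u)\le1$ hold. By (\ref{eq:obs}), on $\cG$ the charge $Q_I$ differs from $O$ by a known constant and an error of at most $2M+1$. Using (\ref{eq:var}),
\[
v_T(I)\ge\tfrac12\,\E\big({\bf 1}_\cG\Var(O\,|\,\cH)\big)-(2M+1)^2\ge c\log r
\]
for $r\ge r_0$, if $r_0$ is large enough.

For the upper bound in $iii)$, define test functions on the ring by $F_{T-r}=0$ and
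\[
F_{T-s}(x)=\Big(1-\frac sr\Big)\frac{|I\cap[x-s,x+s]|}{2s+1},\qquad 0\le s<r .
\]
The increments of $F_{T-s}$ in space and time are $O(1/(s+1))$ on $O(s+1)$ sites near the ends of $I$. They are $O(1/r)$ on $O(r)$ other sites, and zero elsewhere. The sum of all their squares is therefore at most $C\log r$. Let $P_t$ average a function over the pairs of round $t$, and let $\langle\cdot,\cdot\rangle$ be the scalar product of functions on the ring. Then
\[
Q_I=\sum_{t=T-r+1}^T\Big[\langle F_{t-1},\eta_t-P_t\eta_{t-1}\rangle+\langle F_t-F_{t-1},\eta_t\rangle+\langle P_tF_{t-1}-F_{t-1},\eta_{t-1}\rangle\Big].
\]
The first terms are martingale increments. The gate on $\{x,x+1\}$ contributes at most $\frac14(F_{t-1}(x)-F_{t-1}(x+1))^2$ to their variance. Drop these terms, and replace $\eta$ by $\hat\eta$ in the others. The result is a function of the record, and it estimates $Q_I$ with mean square error at most $C\log r$. This completes the proof of $iii)$.

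\bigskip

It remains to prove $iv)$. Given $\eta$, the events $\tilde\eta_t(x)\ne\eta_t(x)$ are independent, and each has probability at most $1-\gamma$. Among the configurations on times $1,\dots,T$ which conserve the charge at every gate, let $\eta'$ be one closest to $\tilde\eta$ in Hamming distance. Call two points adjacent if they are among the four legs of one gate, and split the set where $\eta'\ne\eta$ into connected components. Replacing $\eta'$ by $\eta$ on one component preserves the conservation law. By minimality, $\tilde\eta\ne\eta$ on at least half of each component. The adjacency graph has degree at most $6$, so at most $(6\ee)^k$ connected sets of size $k$ contain a given point. That point thus lies in a component of size $k$ with probability at most $(12\ee\sqrt{1-\gamma})^k$. If $\gamma_1$ is close enough to $1$, it lies in a component of size at least $k$ with probability at most $\ee^{-k}$.

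The sum of $\eta'-\eta$ over the points of a component at a given time does not depend on that time. It therefore vanishes for components with fewer than $T$ points. Hence $\eta'$ has total charge $Q$ except with probability $L\ee^{-T}$, which gives the first two bounds of $iv)$. For the same reason, the error made by $\eta'_T$ on $Q_I$ is at most the number of $x\in I$ for which the component of $(x,T)$ has at least ${\rm dist}(x,I^c)$ points. This number has $\mathbb L^2$ norm at most $2\sum_{k\ge1}\ee^{-k/2}$, which gives the last bound.

\bigskip

We close with the scope of these results. For projective measurements, a record of strength $\gamma$ can be thinned to one of any smaller strength. The strengths for which the lower bound in (\ref{eq:main}) holds therefore form an interval, and by $i)$ and $iv)$ its endpoint lies strictly between $0$ and $1$. Below this point, the best possible treatment of the record needs the same order of time as simply counting the outcomes. Our $\gamma_0$ is very small, and we have not determined the behaviour at the endpoint or excluded an intermediate phase. Nor does the proof cover an observer who knows every gate of a circuit with finite local dimension, because interference between histories of the charge then survives.

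\begin{thebibliography}{99}
\bibitem{model} In \cite{Agrawal,field} the gates are known, and each site may also carry a neutral qudit. The monitored exclusion process used here is obtained there when the dimension of the qudit tends to infinity. It is the starting point of the field theory and of the numerics of \cite{field}, which place the transition near $\gamma=0.2$.
\end{thebibliography}

\end{document}
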